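# Gaussian Fluctuations of Euclidean Matchings with Convex Costs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pair up $n$ uniform random points in $[0,1]^d$ so as to minimize the sum of the $p$-th powers of the distances between partners. We show that for every $d\ge3$ and every $p>1$, including the quadratic cost, the optimal cost is asymptotically normal. Its variance is asymptotic to a positive constant times $n^{1-2p/d}$. The proof does not require the optimal matching to be locally determined. It shows that wherever two boundary conditions produce different matchings, Edmonds' dual solution contains a wide barrier, and this barrier limits their effect on the cost.

## 1 Introduction

The minimum matching of random points is one of the basic problems of geometric probability. Its cost can be approximated to first order by cutting the cube into blocks and matching each block separately. Since the blocks are nearly independent, it is natural to expect Gaussian fluctuations.

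Two difficulties stand in the way. First, the error made at the block boundaries is far larger than the fluctuations. Second, changing a single point can rearrange the matching along an alternating path that crosses the entire cube. When distances are raised to a power $p>1$ there is a third: the cost is not a metric. Paths cannot be shortcut, adding two coincident points can lower the cost, and dual variables can be negative.

In this paper we prove the central limit theorem and the convergence of the variance for all $p>1$ and $d\ge3$ (Theorem 3.1). There is no upper restriction on $p$ in terms of $d$. The main step shows that the error of the block approximation, although large, is almost deterministic (Theorem 3.2).

We first compare the optimal matching of one block with that of the whole sample. At almost every point where they disagree, we find odd sets of large total dual weight that surround the point (Proposition 5.2). We then show that such sets let only a bounded number of alternating paths escape. Consequently, resampling a box of side $\ell$ changes the two optimal costs by the same amount, up to an error of order $\ell\log^p\ell$ (Proposition 6.2). For $d\ge3$ this is negligible compared with the natural scale $\ell^{d/2}$.

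### 1.1 Related work

Laws of large numbers for Euclidean matchings, including power-weighted ones, are treated in the books of Steele (1997) and Yukich (1998). Work on fluctuations has concentrated on $p=1$. Rhee (1994) and Talagrand (1995, Section 11.5) proved concentration bounds, and had to contend with the effect of parity. Feng (2026a) studies upper bounds on the variance. Chatterjee (2019) gives lower bounds on fluctuations for a class of distributions that excludes the uniform one. Houdayer, Boutet de Monvel and Martin (1998) give a heuristic argument and numerical evidence for central limit behavior. D'Achille, Mattesini and Trevisan (2026) prove concentration for Euclidean problems with power costs, and control long edges by two-edge exchanges, as we do. To our knowledge, neither normality nor convergence of the variance was known for our problem for any $p>1$ and $d\ge3$.

Limit laws have recently been obtained for the random assignment problem (Mordant, 2026) and for quadratic optimal transport on the torus (Feng and Mordant, 2026; Feng, 2026b). These problems are bipartite and have no odd-set constraints. Su (2026) studies planar tours through a refinement of the Efron–Stein inequality.

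Closest in method is the work of Krishnan and Ray (2024) on the monomer-dimer ground state in $\mathbb Z^d$. They prove a central limit theorem by excluding infinite alternating paths through local changes of the weights. We also perturb a single vertex of an alternating path. Their argument uses the option of leaving a vertex unmatched, which is absent here, and we do not exclude long paths. The view of odd-set duals as moats is due to Jünger and Pulleyblank (1995). For sums over blocks, our passage from Poisson to fixed sample size follows Kesten and Lee (1996) and Penrose and Yukich (2001).

## 2 Random matchings and blocks

Fix $d\ge3$ and $p>1$. The cost of an edge is $c(uv)=|u-v|^p$. For a multiset $X\subset\mathbb R^d$ of even size, $F(X)$ is the minimum cost of a perfect matching of $X$. For even $n$, let $H_n$ be the value of $F$ on $n$ independent uniform points of $[0,1]^d$. We write $M(v)$ for the partner of $v$ in a matching $M$. Constants $C$ depend only on $d$ and $p$ unless indicated otherwise.

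For $a\ne b$, strict convexity makes the function
$$z\mapsto c(zb)-c(za) \tag{1}$$
strictly increasing in the direction $a-b$. Its level sets therefore have measure zero. It follows that, almost surely, every even subset of a uniform sample together with one fixed point has a unique optimal matching.

It is convenient to rescale. Let $2\le\ell\le L$ be powers of two, and put
$$Q=\big[0,L\lfloor n^{1/d}/L\rfloor\big]^d.$$
We take $n$ large enough that $1\le n/|Q|\le2$. Partition $Q$ into *blocks* $\Lambda$ of side $L$, and these into *boxes* $B$ of side $\ell$.

A *domain* $D$ is either $Q$ or a block. For a configuration $\omega$, let $\omega^D$ consist of its points in $D$, together with a fixed corner of $D$ if their number is odd. Corners added for different domains count as different vertices. Define
$$F_D(\omega)=F(\omega^D),\qquad \Delta(\omega)=F_Q(\omega)-\sum_\Lambda F_\Lambda(\omega).$$
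Finally, $\omega_n$ denotes $n$ independent uniform points of $Q$.

## 3 Fluctuations of the cost: main results

**Theorem 3.1 (Central limit theorem).** *For every $d\ge3$ and $p>1$ there is $\sigma^2\in(0,\infty)$ such that, as $n\to\infty$ through even integers,*
$$n^{2p/d-1}\operatorname{Var}H_n\to\sigma^2,\qquad n^{p/d-1/2}\,(H_n-\mathbb EH_n)\Rightarrow N(0,\sigma^2).$$

The next result is the reason for this behavior.

**Theorem 3.2 (Block approximation).**
$$\lim_{L\to\infty}\ \limsup_{n\to\infty}\ \frac1n\operatorname{Var}\Delta(\omega_n)=0.$$

To prove Theorem 3.2, we color half of the points blue and half red, and resample the red ones. The blue points keep all edges short, whatever the red points do. In Sections 4–6 we work with the *mixed sample* $\omega$, which consists of $n/2$ uniform blue points and an independent uniform Poisson process of red points with mean $n/2$. Section 7 returns to $\omega_n$ and proves both theorems. The proofs of its four auxiliary lemmas are in Appendix A.

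## 4 Short edges and the cost of changing two points

**Lemma 4.1.** *There is an integer $\kappa=\kappa(d)\ge2$ such that, in an optimal matching, at most $\kappa$ edges longer than $4r$ have an endpoint in any given closed ball of radius $r\ge0$.*

*Proof.* Cover the unit sphere by $\kappa$ sets of diameter at most $1/2$. Suppose that $uv$ and $u'v'$ have lengths $t\ge t'>4r$, that $u,u'$ lie in the ball, and that the two directions lie in the same set. Then $|u-u'|<t'$ and $|v-v'|\le2r+(t-t')+t'/2<t$. The edges $uu'$ and $vv'$ are cheaper, a contradiction. ∎

Call a ball *rich* if it contains more than $\kappa$ points. For each rich ball of radius $r$, an optimal matching has an edge of length at most $4r$ lying within $5r$ of the center. If the centers of $k$ such balls are more than $10r$ apart, the corresponding edges $a_ib_i$ are distinct. We can then cover two exposed points $u,v$ by replacing these edges with
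$$ua_1,\ b_1a_2,\ \dots,\ b_kv.$$
We call this a *relay*.

Fix $K>10$ with $1+10/K<2^{1-1/p}$. Let $A\subset Q$ be a rectangular region of diameter at least $1$. Define $\rho(A)$ as the least integer $r\ge1$ such that, for each domain $D\supset A$, one of the following holds:

- $r\ge\operatorname{diam}D$;
- every ball of radius $r$, centered in $D$ within $2Kr$ of $A$, contains more than $\kappa$ blue points of $D$.

If this fails for $r$, then one of at most $C(\operatorname{diam}A)^d$ grid cubes of side comparable to $r$ has at most $\kappa$ blue points. Hence
$$\mathbb P(\rho(A)>r)\le C(\operatorname{diam}A)^de^{-r^d/C},\qquad \mathbb E\rho(A)^q\le C_q\log^q(2+\operatorname{diam}A). \tag{2}$$

**Lemma 4.2.** *Let $A\subset D$ and $r=\rho(A)$. Let $X$ be an even multiset in $D$ that contains the blue points of $D$.*

*(a) In an optimal matching of $X$, the edge at any point within $Kr$ of $A$ has length at most $Kr$.*

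*(b) Let $X'$ be another such multiset, obtained from $X$ by two operations, each inserting or deleting a point of $A$. Then*
$$|F(X)-F(X')|\le\Gamma(A):=C_0\operatorname{diam}(A)\,\rho(A)^p,$$
*where $C_0$ depends only on $d$ and $p$.*

*Proof.* Both claims are immediate if $r\ge\operatorname{diam}D$.

(a) Suppose the edge $uv$ at such a point $u$ has length $t>Kr$, and put $s=Kr/2$. The ball of radius $r$ centered on $uv$ at distance $s$ from $u$ is rich. Remove $uv$ and relay through this ball. The new edges cost at most
$$(s+5r)^p+(t-s+5r)^p<t^p.$$
The inequality holds at $t=2s$ by the choice of $K$, and the gap increases with $t$. This contradicts optimality.

(b) Take an optimal matching of $X$ and remove the edges at deleted points. Either no point of $X'$ is exposed, or two are, both within $Kr$ of $A$. In the latter case, relay along the segment between them, with centers $11r$ apart. Skip the at most two centers whose edges were removed. This adds at most $C(1+\operatorname{diam}(A)/r)$ edges of length at most $Cr$. The reverse inequality is symmetric. ∎

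The bound $\Gamma(A)$ depends only on the blue points.

## 5 Alternating paths and moats

Fix a block $\Lambda$ and put $V=\omega^\Lambda$. Let $M$ and $M^*$ be the optimal matchings of $V$ and $\omega^Q$. In this section $L\to\infty$, and all estimates are uniform in $n$ and $\Lambda$.

### 5.1 A dual solution for both matchings

We use the following form of the theorem of Edmonds (1965). There are real numbers $y_v$ for $v\in V$, and weights $y_S\ge0$ for odd sets $S\subset V$ with $3\le|S|\le|V|-3$, whose total is $F(V)$ and which satisfy
$$y(uv):=y_u+y_v+\sum_{S\text{ separates }u,v}y_S\le c(uv)\qquad(u\ne v).$$
Fix a measurable choice of $y$. Any set may be replaced by its complement. If a perfect matching $N$ of $V$ crosses $S$ exactly $N_S$ times, then $N_S$ is odd, and
$$c(N)-F(V)=\sum_{e\in N}\big(c(e)-y(e)\big)+\sum_Sy_S(N_S-1). \tag{3}$$
In particular, $y=c$ on $M$, and $M$ crosses each set of positive weight exactly once.

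For distinct edges $uu',ww'\in M$, let $y(uu'\mid ww')$ be the total weight of the sets that contain one edge and are disjoint from the other. No set of positive weight is crossed by both edges, so
$$y(uw)+y(u'w')=y(uu')+y(ww')+2\,y(uu'\mid ww'). \tag{4}$$
Therefore
$$2\,y(uu'\mid ww')\le c(uw)+c(u'w'). \tag{5}$$
This bound holds even when the vertex variables are very negative.

We next turn $M^*$ into a matching of $V$. Put $r=\lceil\log L\rceil$. Let $\mathcal E$ be the event that $\rho(\Lambda)\le r$ and that each unit grid cube in $\Lambda$ has at most $r$ sample points. Then $\mathbb P(\mathcal E)\to1$. For the rest of this subsection assume $\mathcal E$, so that the edges of $M$ and $M^*$ at points of $\Lambda$ have length at most $Kr$. Define two boundary layers:

- $Y$ consists of the points of $V$ within $Kr$ of $\partial\Lambda$ and their $M^*$-partners in $V$.
- $Z$ consists of the points of $V$ within $4Kr$ of $\partial\Lambda$ and their $M$-partners.

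Then $Y\subset Z$ and $|Z|\le L^{d-1}r^C$. Moreover, $M^*$ matches $V\setminus Y$ perfectly, and $M$ matches $V\setminus Z$ perfectly.

The sets $Y$ and $Z\setminus Y$ are within Hausdorff distance $Cr$ of the connected set $\partial\Lambda$. So is $Z$ with any two points removed. Each of these sets is therefore connected by steps of length at most $Cr$.

An even set connected by steps of length at most $t$ has a perfect matching with edges of length at most $2t$. This standard fact follows by repeatedly pairing a deepest leaf of a rooted spanning tree with a sibling, or with its parent if it has no sibling.

Let $\widetilde M$ agree with $M^*$ on $V\setminus Y$ and use such a matching on $Y$. The restriction of $M^*$ is optimal for $V\setminus Y$. Comparing it with $M$ on $V\setminus Z$ together with a short matching of $Z\setminus Y$ gives
$$c(\widetilde M)\le F(V)+L^{d-1}r^C. \tag{6}$$
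By uniqueness of optimal matchings, there is no cycle alternating between $M$ and $M^*$. Thus every cycle of $M\triangle\widetilde M$ contains at least two points of $Z$.

Complement the dual sets as needed so that each contains at most half of $Z$. Call $S$ a *moat* if $y_S>0$, $|S\cap Z|\le1$, and $\widetilde M$ crosses $S$ once. A moat is crossed at most twice by $M^*$.

**Lemma 5.1.** *On $\mathcal E$, the sets that are not moats have total weight at most $L^{d-1}r^C$.*

*Proof.* For sets crossed more than once by $\widetilde M$, use (3) and (6). Now suppose that $y_S>0$ and $|S\cap Z|\ge2$. Remove from $Z$ the endpoints of the one edge of $M$ that crosses $S$. What remains is connected by short steps and meets both sides of $S$. So $S$ separates two edges of $M$ inside $Z$ that are within $Cr$ of each other. There are at most $L^{d-1}r^C$ such pairs of edges, and (5) bounds the weight for each by $Cr^p$. ∎

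Let $y'$ be obtained from $y$ by keeping the vertex variables and the moats only. Call $c(e)-y'(e)\ge0$ the *slack* of $e$. By Lemma 5.1 and (6),
$$\text{the edges of }M\text{ and }\widetilde M\text{ have total slack at most }L^{d-1}r^C. \tag{7}$$
Identity (4) also holds for $y'$.

### 5.2 Disagreement forces wide moats

Suppose $\mathcal E$ holds, $v\in V\setminus Z$, and $M(v)\ne M^*(v)$. Define the *width* $W(v)$ as the total weight of the moats that contain $v$ and at least one of $M(v),M^*(v)$. In all other cases put $W(v)=0$. Let
$$E_T=\{v\in\omega\cap\Lambda:\ M(v)\ne M^*(v),\ W(v)\le T\}.$$

**Proposition 5.2.** *For every fixed $T$, $\ \mathbb E|E_T|=o(L^d)$.*

The intuition is as follows. Where the moats are narrow, the alternating sums of costs along a disagreement path stay bounded. Their empirical distributions before and after a typical vertex must then nearly agree at some scale. But moving that vertex translates one distribution relative to the other, so such agreement is unlikely.

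*Proof.* The complement of $\mathcal E$ and the set $Z$ contribute $o(L^d)$. Assume $\mathcal E$, and let $U$ be the vertex set of the cycles of $M\triangle\widetilde M$.

**Step 1: a potential along the cycles.** If a moat $S$ contains $v\in U$, then the cycle through $v$ is not contained in $S$. It therefore crosses $S$ on exactly one edge of each matching. Walk from $v$ along the cycle, starting with its $M$-edge. Put $\epsilon(S,v)=1$ if the walk first leaves $S$ on an $M$-edge, and $\epsilon(S,v)=-1$ otherwise. Define
$$\psi(v)=y_v+\sum_{\text{moats }S\ni v}\epsilon(S,v)\,y_S.$$
For an edge $uv$ of a cycle, a moat containing both endpoints has opposite signs at them. A moat containing only one endpoint has sign $1$ there. Hence
$$\psi(u)+\psi(v)=y'(uv). \tag{8}$$

Let $v\in U\setminus Z$, and write $a=M(v)$, $b=M^*(v)$, $b'=M(b)$. No moat contains $a$ and $b$ without $v$, since it would contain the rest of the cycle and so two points of $Z$. Consequently
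$$\tfrac12\big(y'(va)+y'(vb)-y'(ab)\big)=y_v+\sum_{\text{moats }S\ni v,\ a,b\notin S}y_S,$$
and this differs from $\psi(v)$ by at most $W(v)$. By (4) and feasibility,
$$y'(va)+y'(bb')-c(vb')\le y'(ab)\le c(ab).$$
Thus, if $va$, $vb$ and $bb'$ have length at most $R\ge1$ and slack at most $1$, then $|\psi(v)|\le W(v)+2(2R)^p$.

Fix $\alpha>0$. By Lemma 4.1, we can choose $R$ so that, for large $L$, at most $\alpha L^d$ edges of $M\cup M^*$ at points of $\Lambda$ are longer than $R$. Put
$$T'=T+2(2R)^p,\qquad U_0=\{v\in U:|\psi(v)|\le T'\}.$$
By (7),
$$|E_T|\le|U_0|+C\alpha L^d+o(L^d). \tag{9}$$

**Step 2: comparing adjacent windows.** Let $\gamma$ be the standard Gaussian measure on $\mathbb R$. For $t\in\mathbb R$, let $\Phi(t)\in L^2(\gamma)$ be the function $\theta\mapsto e^{i\theta t}$. Then
$$\langle\Phi(s),\Phi(t)\rangle=e^{-(s-t)^2/2},\qquad\|\Phi(s)-\Phi(t)\|\le|s-t|.$$
The map $\tau=\widetilde M\circ M$ permutes $U$. Define
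$$a_k(v)=\frac1k\sum_{i=0}^{k-1}\Phi\big(\psi(\tau^{-i}v)\big).$$
Since $a_{2k}(\tau^kv)$ is the average of $a_k(v)$ and $a_k(\tau^kv)$, the parallelogram law gives
$$\sum_{v\in U}\|a_k(v)-a_k(\tau^kv)\|^2=4\sum_{v\in U}\big(\|a_k(v)\|^2-\|a_{2k}(v)\|^2\big). \tag{10}$$
The sum of (10) over $k=1,2,4,\dots,2^{J-1}$ is at most $4|U|$.

Put $\beta=\alpha e^{-T'^2}$, and fix $0<\eta\le\beta/8$ and $J$. For $v\in U$, write its cycle as $(v_i)$, with $v_0=v$ and $v_1=M(v)$. For each of the $J$ values of $k$, discard the points $v\in U_0$ of the following four kinds.

1. Fewer than $\alpha k$ indices $i\in[0,k)$ have $\tau^{-i}v\in U_0$. Any window of $k$ consecutive iterates contains fewer than $\alpha k$ such points, as one sees by considering the last of them. Averaging over windows, there are at most $\alpha|U|$ in total.
2. $\|a_k(v)-a_k(\tau^kv)\|>\eta$. By (10), there are at most $4|U|/(J\eta^2)$ such points on average over $k$.
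3. The walk $v_{-2k},\dots,v_{2k}$ meets $Z$ or has total slack greater than $\eta$. By (7), there are $o(L^d)$ such points.
4. An edge of $M$ or $M^*$ at $v_1$ is longer than $R$. There are at most $2\alpha L^d$ such points.

Consider a remaining $v$. Its walk avoids $Z$, so it has distinct vertices and alternates between $M$ and $M^*$. Define $h_0=0$ and
$$h_{i+1}-h_i=c(v_{2i+1}v_{2i+2})-c(v_{2i}v_{2i+1}),$$
$$u^-=\frac1k\sum_{i=-k+1}^0\Phi(h_i),\qquad u^+=\frac1k\sum_{i=1}^k\Phi(h_i-h_1).$$
By (8), $|\psi(\tau^iv)-\psi(v)-h_i|\le\eta$ for $|i|\le k$. Since $v$ is not of the first kind, $\|a_k(v)\|\ge\beta$. It follows that
$$\|\Phi(h_1)u^+-u^-\|\le3\eta,\qquad\|u^+\|\ge\beta/2. \tag{11}$$

**Step 3: moving one vertex.** Call a sample point $z\in\Lambda$ *resonant* if it is the vertex $v_1$ of a path $v_{-2k},\dots,v_{2k}$ with these properties:

- its vertices are distinct sample points of $\Lambda$;
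- it alternates between $M$ and $M^*$, with $v_0=M(z)$;
- both edges at $z$ have length at most $R$;
- it satisfies (11).

Every remaining $v$ has a resonant partner $M(v)$. Resonance does not refer to the dual solution or to $\mathcal E$.

**Claim 5.3.** *For $\eta$ small in terms of $\beta$, and for fixed $u^\pm$, the values of $h_1$ satisfying (11) lie in an interval of length $C_\beta\eta$.*

*Proof.* For $s\ne0$ and $0<\varepsilon\le1$, the set where $|e^{i\theta s}-1|\le\varepsilon\min(|s|,1)$ has $\gamma$-measure at most $C\varepsilon$. Since $|u^+|\le1$,
$$\|(\Phi(s)-1)u^+\|^2\ge\varepsilon^2\min(s^2,1)\,(\beta^2/4-C\varepsilon).$$
If $s$ is the difference of two admissible values, the left side is at most $36\eta^2$. Take $\varepsilon=\beta^2/(8C)$. ∎

Condition on all sample points except $z$, and specify its partners $a=M(z)$ and $b=M^*(z)$. For $z\in\Lambda$, the remaining edges of both matchings are then determined, since they form the unique optimal matchings of the remaining points. So $u^\pm$ do not depend on the position of $z$, whereas $h_1=c(zb)-c(za)$. Define
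$$\chi(\delta)=\int_{|w|\le2R}\ \sup_{|I|\le\delta}\ \operatorname{Leb}\{z:|z|\le R,\ |z-w|^p-|z|^p\in I\}\,dw,$$
where $I$ ranges over intervals. By (1) and dominated convergence, $\chi(\delta)\to0$ as $\delta\to0$.

Given their number, the sample points are independent and uniform, and ordered triples of them have bounded intensity. Summing over $(z,a,b)$, the expected number of resonant points is at most $CL^d\chi(C_\beta\eta)$.

Averaging over $k$ and using (9), we obtain
$$\mathbb E|E_T|\le C\Big(\alpha+\frac1{J\eta^2}+\chi(C_\beta\eta)\Big)L^d+o(L^d).$$
Choose $\alpha$ small, then $\eta$ small, and then $J$ large. ∎

## 6 Resampling one box

Fix a box $B\subset\Lambda$. Condition on the blue points, the red points outside $B$, and the parity of the number of red points in $B$. Write $\operatorname{Var}_B$ for the resulting conditional variance. Let $g(x)$ be the value of $F_Q-F_\Lambda$ when the red configuration in $B$ is $x$. Then $\operatorname{Var}_B\Delta=\operatorname{Var}_Bg$.

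The next lemma says that a single point of large width forces $g$ to be nearly maximal.

**Lemma 6.1.** *For every $m$ there is $T=T(\ell,m)>0$ with the following property. Suppose $\rho(B)\le m$, $|x|\le m$, and some $v\in x$ has $W(v)>T$. Then every configuration $x'$ in $B$ of the same parity, with $|x'|\le m$, satisfies*
$$g(x')\le g(x)+6\Gamma(B).$$

*Proof.* Regard the points of $x'$ as new vertices. Let $\omega'$ and $V'$ result from replacing $x$ with $x'$, and let $M'$ be an optimal matching of $V'$. Let $H$ consist of $x$ and those $M'$-partners of points of $x'$ that lie in $V$. By Lemma 4.2(a), all $M$-edges at $H\cup\{M^*(v)\}$ lie within $2Km$ of $B$.

Remove from $M'$ the edges that meet $x'$, and match $H$ arbitrarily. This gives a perfect matching $\widehat M$ of $V$ with $c(\widehat M)\le F(V)+C(\ell,m)$. By (3), the sets crossed more than once by $\widehat M$ have total weight at most $C(\ell,m)$.

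Each moat counted in $W(v)$ contains the $M$-edge at $v$ or the $M$-edge at $M^*(v)$, because $M$ crosses it only once. By (5), those among them that are disjoint from some $M$-edge at $H$ have total weight at most $C(\ell,m)$.

For large $T$, there is therefore a moat $S$ that is crossed once by $\widehat M$ and meets every $M$-edge at $H$. It contains all but at most one point of $H$. Put $S^+=S\cup x\cup x'$. Then:

- At most two edges of $M'$ leave $S^+$: one belonging to $\widehat M$, and one ending in $H\setminus S$.
- At most three edges of $M^*$ leave $S^+$: two from $S$, and one from $x\setminus S$.

Every point of $x\cup x'$ is an endpoint of a path of $M^*\triangle M'$. The only other possible endpoint in $S^+$ is the corner of $\Lambda$. So all but at most six points of $x\cup x'$ are joined to one another by these paths.

Exchange $M^*$ and $M'$ along the paths with both ends in $x\cup x'$. The total cost is unchanged. The resulting matchings cover sets that differ from $(\omega')^Q$ and from $V$, respectively, in at most six points of $B$. Lemma 4.2(b) gives
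$$F_Q(\omega')+F(V)\le F_Q(\omega)+F(V')+6\Gamma(B),$$
which is the claim. ∎

**Proposition 6.2.** *For fixed $\ell$, as $L\to\infty$, uniformly in $n$ and $\Lambda$,*
$$\Big(\frac\ell L\Big)^d\sum_{B\subset\Lambda}\mathbb E\operatorname{Var}_B\Delta\le C\ell^2\log^{2p}\ell+o(1).$$

*Proof.* Fix $m\ge\kappa+2$, take $T$ from Lemma 6.1, and write $\Gamma=\Gamma(B)$. Let $q$ be the conditional probability that $x$ contains a point of $E_T$. Let $\mathcal C$ be the union of the spaces $B^k$ with $\kappa\le k\le m$ and $k$ of the prescribed parity.

**Claim 6.3.** *There is $\varepsilon=\varepsilon(\ell,m)>0$ such that, if $\rho(B)\le m$ and $q\le\varepsilon$, then the oscillation of $g$ on $\mathcal C$ is at most $6\Gamma+1$.*

*Proof.* Put $f=(\max_{\mathcal C}g-6\Gamma-g)_+$. By Lemma 4.2(a), $f$ is $C(\ell,m)$-Lipschitz on each $B^k$.

Consider a configuration $x$ with unique optimal matchings and no point in $E_T$. If every point of $x$ has the same partner in $M$ and $M^*$, then $g$ is constant near $x$. Otherwise some point has width greater than $T$, and $f(x)=0$ by Lemma 6.1. Thus $\nabla f=0$ almost everywhere outside a subset of $B^k$ of measure at most $C(\ell,m)q$.

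By the Arzelà–Ascoli theorem, uniformly Lipschitz functions on $B^k$ whose gradients tend to zero in measure have oscillations tending to zero. For small $\varepsilon$, the oscillation of $f$ on each $B^k$ is therefore at most $1/m$.

It remains to connect different values of $k$. Suppose a location carries at least $\kappa+2$ points. By Lemma 4.1 with $r=0$, an optimal matching pairs two of them, so deleting two does not change the optimum. Hence $g$ has the same value on $k$ copies and on $k+2$ copies of a point whenever $k\ge\kappa$. Since $f$ vanishes at a maximizer of $g$, it is at most $1$ throughout $\mathcal C$. ∎

Now let $x,x'$ be conditionally independent red configurations in $B$. Lemma 4.2(b) always gives $|g(x)-g(x')|\le(|x|+|x'|)\Gamma$. Let $\mathcal B$ be the event that $\rho(B)>m$, or $q>\varepsilon$, or one of $|x|,|x'|$ lies outside $[\kappa,m]$. By Claim 6.3, (2) and the Cauchy–Schwarz inequality,
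$$\mathbb E\operatorname{Var}_B\Delta\le C\ell^2\log^{2p}\ell\,\big(1+\ell^{2d}\,\mathbb P(\mathcal B)^{1/2}\big).$$
We have $\mathbb P(|x|<\kappa)\le Ce^{-\ell^d/C}$. Choose $m$ so large that $\mathbb P(\rho(B)>m)$ and $\mathbb P(|x|>m)$ are at most $\ell^{-4d}$. Finally, the average of $\mathbb P(q>\varepsilon)$ over $B\subset\Lambda$ is at most $\varepsilon^{-1}(\ell/L)^d\,\mathbb E|E_T|$. This tends to zero by Proposition 5.2. ∎

## 7 From boxes to the whole sample, and proofs of Theorems 3.1 and 3.2

Two sources of variance remain: the parities of the boxes, and the difference between a Poisson and a fixed number of red points. Let $\pi$ be the vector of parities of the red counts in the boxes.

**Lemma 7.1 (Parities).** *For the mixed sample,*
$$\mathbb E\operatorname{Var}\big(\mathbb E[\Delta\mid\mathrm{blue},\pi]\ \big|\ \mathrm{blue}\big)\le Cn\,\ell^{2-d}\log^{2p}\ell.$$

**Lemma 7.2 (Fixing the number of points).** *There is $\delta_0>0$ such that, for fixed $\delta\in(0,\delta_0)$ and large $n$,*
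$$\operatorname{Var}\Delta(\omega_n)\le C\delta^{-1}\,\mathbb E\operatorname{Var}\big(\Delta(\omega)\mid\mathrm{blue}\big)+C\delta^2n.$$

**Proof of Theorem 3.2.** Given the blue points and $\pi$, the red configurations in different boxes are independent. The Efron–Stein inequality gives
$$\mathbb E\operatorname{Var}(\Delta\mid\mathrm{blue},\pi)\le\sum_B\mathbb E\operatorname{Var}_B\Delta.$$
Combining this with Proposition 6.2 and Lemmas 7.1 and 7.2,
$$\limsup_{L\to\infty}\ \limsup_{n\to\infty}\ \frac1n\operatorname{Var}\Delta(\omega_n)\le C\delta^{-1}\ell^{2-d}\log^{2p}\ell+C\delta^2.$$
Let $\ell\to\infty$, using $d\ge3$, and then let $\delta\to0$. ∎

For Theorem 3.1 we also need the limit law of the sum over blocks, and a lower bound on the variance.

**Lemma 7.3.** *For fixed $L$, let $S_n=\sum_\Lambda F_\Lambda(\omega_n)$. There is $\sigma_L\in[0,\infty)$ such that $n^{-1}\operatorname{Var}S_n\to\sigma_L^2$ and $n^{-1/2}(S_n-\mathbb ES_n)\Rightarrow N(0,\sigma_L^2)$.*

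**Lemma 7.4.** *For large even $n$, $\ \operatorname{Var}F(\omega_n)\ge n/C$.*

**Proof of Theorem 3.1.** Put $\xi_n=n^{p/d-1/2}(H_n-\mathbb EH_n)$. Scaling gives $F(\omega_n)=|Q|^{p/d}H_n$, and $|Q|/n\to1$ for fixed $L$. By Theorem 3.2 and Lemma 7.3,
$$\lim_{L\to\infty}\ \limsup_{n\to\infty}\ \big\|\xi_n-n^{-1/2}(S_n-\mathbb ES_n)\big\|_2=0.$$
Since $\xi_n$ does not depend on $L$, the numbers $\sigma_L$ converge to a finite limit $\sigma$. It follows that $\|\xi_n\|_2\to\sigma$ and $\xi_n\Rightarrow N(0,\sigma^2)$. Lemma 7.4 gives $\sigma>0$. ∎

## 8 Discussion

The usual route to a central limit theorem for a geometric optimization problem is to show that the solution near a point is determined by nearby data. For matchings, a weaker statement is enough. Distant data may change the solution, but where they do, the dual solution limits the interaction to a bounded number of paths.

The argument does not cover the plane, where the cost of rejoining one path across a box is comparable to the fluctuations in that box. It also gives no rate of convergence and no formula for $\sigma^2$. The traveling salesman problem appears to need a further idea, since exchanging two tours along an alternating path need not preserve connectivity.

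## Appendix A. Missing proofs of Section 7

**Proof of Lemma 7.1.** Let $N_e$ and $N_o$ be a Poisson variable conditioned to be even and odd. Size-biasing $N_e$ gives $1+N_o$, and size-biasing $N_o$ gives $1+N_e$. Size-biasing increases a variable stochastically, so $|N_e-N_o|=1$ under the quantile coupling. We can therefore switch the red parity of a region by inserting or deleting one point.

Fix a domain $D$ and the blue points. Partition $D$ into its intersections with the dyadic cubes of side $s=\ell,2\ell,4\ell,\dots$, stopping when there is only one part. Reveal the red parities from the coarsest partition to the finest.

Given the parities at one level, its parts are independent. Changing the parities of the children of a part $A$, while keeping their sum even or odd as prescribed, can be coupled with an even number of insertions and deletions in $A$, at most $2^d$ in all. By Lemma 4.2(b), this changes the conditional expectation of $F_D$ by at most $2^{d-1}\Gamma(A)$. Switching the parity of $D$ itself changes one point and the corner, and so costs at most $\Gamma(D)$.

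Apply the Efron–Stein inequality at each level, and add the martingale variances. By (2),
$$\mathbb E\operatorname{Var}\big(\mathbb E[F_D\mid\mathrm{blue},\pi]\mid\mathrm{blue}\big)\le C\sum_s\frac{|D|}{s^d}\,s^2\log^{2p}s\le C|D|\,\ell^{2-d}\log^{2p}\ell.$$
Use this for $Q$ and for each block. The block terms are independent given the blue points, and the lemma follows. ∎

**Proof of Lemma 7.2.** Color $m_0=n/2$ points of $\omega_n$ red and the rest blue. By the Efron–Stein inequality and symmetry,
$$\operatorname{Var}\Delta(\omega_n)\le2\,\mathbb E\operatorname{Var}\big(\Delta(\omega_n)\mid\mathrm{blue}\big). \tag{12}$$

Fix the blue points, and let the red points be Poisson, with total number $N$. Put $f=\Delta-\mathbb E[\Delta\mid\mathrm{blue}]$. Divide $Q$ into $J=|Q|$ unit cubes $b$, and let $\zeta$ be the vector of their red parities. Adding two points to $b$ changes $f$ by at most $2\Gamma(b)$. Put $G=\sum_b\Gamma(b)^2$.

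Given $\zeta$, the counts have the form $\zeta_b+2Y_b$, where the $Y_b$ are independent and have log-concave laws. So $P_m=\mathbb P(N=m\mid\zeta)$ is log-concave along its progression of step two. Also, $\operatorname{Var}(N\mid\zeta)\ge n/C$.

Suppose $P_{m_0}>0$. Let $j_*$ be the least positive even integer for which both $P_{m_0\pm j_*}<P_{m_0}/2$. Minimality gives $j_*P_{m_0}\le4$. Log-concavity gives $P_{m_0\pm j}\le2^{-j/j_*}P_{m_0}$ for $j\ge j_*$. Hence $\operatorname{Var}(N\mid\zeta)\le Cj_*^2$, and so $j_*\ge\delta_0\sqrt n$ for a constant $\delta_0>0$. For $\delta<\delta_0$ it follows that
$$\sum_{|m-m_0|\le\delta\sqrt n}P_m\ge C^{-1}\delta\sqrt n\,P_{m_0}. \tag{13}$$

Efron (1965) showed that a vector of independent log-concave integer variables, conditioned on its sum, is stochastically increasing in that sum. By Strassen's coupling theorem, the red configurations given $(\zeta,N=m)$ and $(\zeta,N=m_0)$ can therefore be coupled so that one is obtained from the other by adding $|m-m_0|/2$ pairs, each within a unit cube.

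Randomly permuting the cubes of equal parity makes the numbers of added pairs exchangeable within each parity class. Let $s(\zeta)$ be the size of the smallest nonempty class. For $|m-m_0|\le\delta\sqrt n$ with $P_m>0$, the Cauchy–Schwarz inequality gives
$$\mathbb E[f^2\mid\zeta,N=m_0]\le2\,\mathbb E[f^2\mid\zeta,N=m]+C\delta^2n\,G/s(\zeta).$$
Average over these $m$ with weights $P_m$, and use (13):
$$\mathbb E[f^2\mid\zeta,N=m_0]\le\frac{C\,\mathbb E[f^2\mid\zeta]}{\delta\sqrt n\,P_{m_0}}+\frac{C\delta^2n\,G}{s(\zeta)}.$$

Now average over $\zeta$ given $N=m_0$, using $\mathbb P(N=m_0)\ge1/(C\sqrt n)$. Each unit cube has odd parity with probability between $0.3$ and $0.5$. Hoeffding's inequality therefore gives $\mathbb E[1/s(\zeta)\mid N=m_0]\le C/J$. We obtain
$$\mathbb E[f^2\mid N=m_0]\le C\delta^{-1}\mathbb Ef^2+C\delta^2n\,G/J.$$
The left side bounds the conditional variance in (12). Averaging over the blue points completes the proof, since $\mathbb EG\le CJ$ by (2). ∎

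**Proof of Lemma 7.3.** Let $\lambda=n/|Q|$, so that $\lambda\to1$. Let $\mu$ be the expected change in $F_\Lambda$ when a uniform point is added to a Poisson process of intensity $\lambda$ in $\Lambda$. Put
$$S(X)=\sum_\Lambda\big(F_\Lambda(X)-\mu|X\cap\Lambda|\big).$$
Let $\omega_m$ be the first $m$ points of a uniform sequence in $Q$, and let $N$ be an independent Poisson variable of mean $n$.

Then $S(\omega_N)$ is a sum of $|Q|/L^d$ independent, identically distributed terms. Their moments are bounded and their variance converges. Lyapunov's theorem gives both conclusions for $S(\omega_N)$.

The increments $R_m=S(\omega_{m+1})-S(\omega_m)$ are bounded by $C(L)$. Take $m<m'$ within $n^{2/3}$ of $n$. With probability $1-o(1)$, the two added points fall in different blocks. The contents of those blocks are within $o(1)$, in total variation, of independent Poisson processes. By the choice of $\mu$, we have $\mathbb ER_mR_{m'}=o(1)$ uniformly. Consequently
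$$\mathbb E\big(S(\omega_N)-S(\omega_n)\big)^2\le o(1)\,\mathbb E(N-n)^2+C(L)\,\mathbb E|N-n|+o(1)=o(n).$$
Both conclusions pass to $S(\omega_n)=S_n-\mu n$. ∎

**Proof of Lemma 7.4.** Let $R$ be a large constant. Place at least $n/C$ disjoint cubes of side $12R$ in $Q$. Call such a cube, with center $z$, *shielded* if both of the following hold:

- The ball of radius $R$ about $z$ contains exactly two points $u,v$, both within distance $1$ of $z$.
- Every unit ball centered in the annulus $R+1\le|w-z|\le5R$ is rich.

Each cube is shielded with probability bounded away from zero.

We claim that in a shielded cube $u$ is matched to $v$. Otherwise their partners $u',v'$ are at distance at least $R-1$ from them. The proof of Lemma 4.2(a), with $r=1$ and $s=3R/2$, shows that both edges have length at most $3R$.

Remove these two edges, match $u$ to $v$, and relay from $u'$ to $v'$ through the annulus. For the centers of the relay, take a shortest path with steps at most $30$ in a maximal $11$-separated subset of the annulus. This path has $O(R)$ steps, so the new edges cost at most $2^p+O(R)$. For large $R$ this is less than $2(R-1)^p$, a contradiction.

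Now condition on which cubes are shielded and on all points other than their central pairs. Those pairs are independent and uniform in their unit balls. The optimal cost is a constant plus the sum of their costs $|u-v|^p$. Its conditional variance is thus a positive constant times the number of shielded cubes, and the expectation of that number is at least $n/C$. ∎
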